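\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\defeq}{\stackrel{\mathrm{def}}{=}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\B}{\mathcal B}
\newcommand{\Hi}{\mathsf{Hi}}
\newcommand{\Lo}{\mathsf{Lo}}

\title{Work-Efficient Bipartite Matching and Matrix Scalability\\ Below Square-Root Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parallel complexity of maximum matching in an $n$-vertex bipartite graph, the problem that determines whether a nonnegative matrix can be scaled to be doubly stochastic. We give a randomized exact algorithm with $n^{2+o(1)}$ work and $n^{2/5+o(1)}$ depth. On dense graphs the work is almost linear, and the depth is polynomially below the $\tO(\sqrt n)$ bound that [van den Brand, Gholizadeh, Jiang, de Vos 2025] obtained from interior point methods.
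\end{abstract}

\section{Introduction}

In the \emph{matrix scaling} problem one multiplies the rows and columns of a square matrix by positive numbers so that every row and column sums to $1$. A nonnegative matrix can be scaled to arbitrary accuracy exactly when its support, viewed as a bipartite graph, has a perfect matching~\cite{SK67,LSW00}. Thus a high-accuracy algorithm for general nonnegative matrices has to solve bipartite matching.

For symmetric $M$-matrices, scaling is now known to be highly parallel. Vladu~\cite{Vla25} went below the square-root iteration bound of interior point methods (IPMs), and Liu, Sidford, and Tu~\cite{LST26} then obtained near-linear work and poly-logarithmic depth. Every such matrix has a scaling, so the combinatorial difficulty of the nonnegative case does not arise. This paper addresses that difficulty.

Bipartite matching can be solved sequentially in almost-linear, and by a recent preprint near-linear, time~\cite{CKL22,NL26}. It can also be solved in poly-logarithmic depth~\cite{KUW86,MVV87,CGG26}, but the best work bound at that depth is the cost of matrix multiplication~\cite{San08}, now $n^{9/4+o(1)}$. Among algorithms whose work is almost linear, even just on dense graphs, the best depth is $\tO(\sqrt n)$.\footnote{The notation $\tO(\cdot)$ suppresses poly-logarithmic factors. A bound $n^{c+o(1)}$ means that for each fixed $\delta>0$ there is an algorithm achieving $O(n^{c+\delta})$.} It is due to van den Brand, Gholizadeh, Jiang, and de Vos~\cite{BGJV25}, and it equals the iteration count of the Lee--Sidford IPM~\cite{LS14}. This leads to our question: \emph{can exact bipartite matching be solved work-efficiently in depth polynomially smaller than $\sqrt n$?}

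\paragraph{Our Results.} We show that it can on dense graphs.

\begin{theorem}\label{thm:main}
A maximum matching of an $n$-vertex bipartite graph can be computed with high probability in $n^{2+o(1)}$ work and $n^{2/5+o(1)}$ depth.
\end{theorem}

To our knowledge, $n^{2+o(1)}$ work and $n^{1/2-\Omega(1)}$ depth was not previously known even for deciding whether a perfect matching exists.

\begin{corollary}\label{cor:main}
Within the same bounds we can find a maximum family of vertex-disjoint paths between two vertex sets of an $n$-vertex digraph. We can also decide whether a nonnegative $n\times n$ matrix can be scaled to arbitrary accuracy, and whether it can be scaled exactly.
\end{corollary}

The main technical result is Theorem~\ref{thm:ordered}. Given a digraph with ordered vertices, it finds either many disjoint paths or a fractional cut whose error on each edge depends on how far the edge jumps in the order.

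\paragraph{Additional Related Work.} Our proof draws on three lines of work.

\paragraph*{\normalfont\itshape Flows on Dense Graphs.} Measuring an edge by its span in a vertex order, and obtaining the order from a directed expander hierarchy, are ideas of the sequential weighted push-relabel algorithm~\cite{BBST24}. Section~\ref{sec:order} is a vertex-capacitated version of the weak hierarchy with shortcuts in~\cite{BBL25}, built with the cut-matching game~\cite{KRV09,Lou10}. A related parallel reduction to acyclic graphs appears in~\cite{HJS26}. We prove the version we need because our solver requires unit vertex capacities.

\paragraph*{\normalfont\itshape Algebraic Algorithms.} Representing matchings and disjoint paths by random matrices, and maintaining them under low-rank updates, is classical; see~\cite{Har09,CLL13}. Our routine for common bases adapts the random-subset method of~\cite{KUW86}. Fast matrix multiplication on small subproblems was recently used to go below $\sqrt n$ depth for reachability and shortest paths in dense digraphs~\cite{ABPS26,HLMT26}.

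\paragraph*{\normalfont\itshape Scaling and Sampling.} Section~\ref{sec:many} minimizes a scaling potential by steps that are small in $\ell_\infty$, as in~\cite{CMTV17,ALOW17}. The sampling of edges by exponential weights in Section~\ref{sec:few} is close to that of Assadi~\cite{Ass24}.

\paragraph{Preliminaries.} We use a randomized PRAM in which an arithmetic operation, including an evaluation of $\exp$, takes one step. The letter $C$ denotes a sufficiently large constant. For weights $x$ on the arcs of a digraph, $\dv x$ is outflow minus inflow, and $\partial Z$ is the set of arcs with exactly one end in $Z$. We use four known results.

\begin{fact}[\cite{Ope26,Uzn26,ABZ26,KP91}]\label{f:mm}
Over a sufficiently large prime field, products, determinants, and inverses of $b\times b$ matrices take $b^{9/4+o(1)}$ work. A product with dimensions $b,b,\lceil\sqrt b\rceil$, in any order, takes $b^{2+o(1)}$ work. All have depth $\tO(1)$, and determinants and inverses are randomized.
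\end{fact}

\begin{fact}[\cite{BGJV25}]\label{f:ipm}
A maximum matching of a $b$-vertex bipartite graph can be found with high probability in $\tO(b^2)$ work and $\tO(\sqrt b)$ depth.
\end{fact}

\begin{fact}[\cite{AKL24}]\label{f:flow}
In an undirected capacitated graph with $m$ edges, a $(1-\delta)$-approximate maximum flow and a $(1+\delta)$-approximate minimum cut between two vertices can be found with high probability in $\tO(m\delta^{-3})$ work and $\tO(\delta^{-3})$ depth.
\end{fact}

\begin{fact}[Flow rounding~\cite{Coh95}]\label{f:round}
A fractional matching of size $z$ in an $n$-vertex bipartite graph can be rounded to a matching of size at least $z-n^{-10}$ in $\tO(n^2)$ work and $\tO(1)$ depth.
\end{fact}

A \emph{network} is a digraph on the ordered set $[N]$ with disjoint sets $S$ and $T$ of sources and sinks, such that no edge enters $S$ or leaves $T$. Its \emph{split graph} is bipartite, with left nodes $L=\{v^+:v\notin T\}$ and right nodes $R=\{v^-:v\notin S\}$. It has an edge $u^+v^-$ for every edge $(u,v)$, and a \emph{loop} $v^+v^-$ for each of the $N_0$ vertices outside $S\cup T$. The split graph has a matching of size $N_0+k$ if and only if the network has $k$ vertex-disjoint $S$--$T$ paths. The paths are recovered by list ranking from the symmetric difference of the matching and the loops.

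For $y\in\mathbb R^{L\cup R}$, set $y(v^-)\defeq1$ for $v\in S$ and $y(v^+)\defeq0$ for $v\in T$. Define
\[
\ell(v)\defeq y(v^-)-y(v^+),\qquad
\val(y)\defeq\sum_{v\in[N]}\ell(v)=\sum_{l\in L}(1-y(l))+\sum_{r\in R}y(r)-N_0.
\]
A \emph{$\theta$-valid labeling} is a vector $y\in[0,1]^{L\cup R}$ together with a nondecreasing $p:[N]\to[0,1]$ such that
\begin{equation}\label{eq:valid}
y(u^+)-y(v^-)\le\theta\,|p(u)-p(v)|\quad\text{for every edge $u^+v^-$ of the split graph.}
\end{equation}
Since loops are included, a valid labeling has $\ell\ge0$.

\section{Technical Overview}

It suffices to find a $1/\tO(1)$ fraction of a maximum family of disjoint augmenting paths. Suppose we seek $k$ paths in a digraph on $N$ vertices.

\paragraph{Ordered Graphs.} In a topologically ordered acyclic graph, a path has at most $N/w$ edges of span $w$ or more. A dual solution can therefore tolerate an error of about $w/N$ on each edge of span about $w$. There are $O(Nw)$ such edges. If the dual variables travel a bounded total distance, these edges need only $N/w$ inspections, for $O(N^2)$ work in total. As in~\cite{BBST24}, this controls the work. The task is to control the depth as well.

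\paragraph{Many Paths.} An error of $k/N$ on every edge is also affordable. We minimize a matrix scaling potential in which every edge has its own temperature, proportional to its tolerance. An undirected flow computation on a sparse sample either completes a fractional matching or supplies a descent direction. This takes about $N/k$ rounds, which suffices when $k>N^{3/5}$.

\paragraph{Few Paths.} Smaller families may consist of very long paths. We divide the order into $N^{1/5}$ blocks of size $b=N^{4/5}$ and make travel inside a block free. A primal-dual algorithm then needs only about $N^{1/5}$ labels and $N^{1/5}$ rounds. However, each round must solve a flow problem through all blocks, and it can spend only $b^{2+o(1)}$ work on a block. Running the algorithm of~\cite{BGJV25} on the blocks in every round would cost too much depth, and inverting their matrices in every round would cost too much work.

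\paragraph{The Key Observation.} The matching inside a block is not needed until the end. Before that, it is enough to know which sets of nodes can be joined by disjoint residual paths, and this is recorded by the minors of one matrix per block. These matrices are computed once, at total cost $N^{1/5}b^{9/4+o(1)}=N^{2+o(1)}$. By rectangular multiplication, sending $\sqrt b$ paths through a block and updating its matrix costs $b^{2+o(1)}$, essentially the cost of reading the block. Hence about $N^{1/5}$ batches handle $N^{1/5}\sqrt b=N^{3/5}$ paths. Each batch takes one backward and one forward sweep over the labels, so the total depth is about $N^{2/5}$.

\paragraph{General Digraphs.} We build an order in which backward edges are accounted for by well-connected clusters, except for edges touching an exceptional set $F$. Our solver runs the cut-matching game on $F$ using the current order. The outcome is a new order whose exceptional set is half as large.

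\paragraph{Limitations of Our Approach.} The work is almost linear only on dense graphs. The block matrices encode neither costs nor large capacities. In particular, we decide scalability but do not compute high-accuracy scaling factors. Computing them work-efficiently below $\sqrt n$ depth remains open.

\section{Efficient Parallel Bipartite Matching}

Sections~\ref{sec:many} and~\ref{sec:few} prove the following theorem for large and small $k$, respectively. Section~\ref{sec:order} derives Theorem~\ref{thm:main} from it.

\begin{theorem}\label{thm:ordered}
Given a network on $[N]$, a number $\theta\in(0,1)$, and a positive integer $k\ge\theta|S|$, we can find with probability at least $2/3$ either $k$ vertex-disjoint $S$--$T$ paths or a $\theta$-valid labeling with $\val(y)\le5k$. The work is $N^{2+o(1)}\poly(1/\theta)$ and the depth is $N^{2/5+o(1)}\poly(1/\theta)$.
\end{theorem}

Both outputs can be checked, so repetition boosts the success probability. By adding isolated vertices, we assume that $N$ is large and $N\ge1/\theta$. We also assume $k\le N$, since $y=0$ is valid and has value $|S|$.

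\subsection{Finding Many Paths by Scaling}\label{sec:many}

Let $p(v)\defeq v/N$, $\Lambda\defeq10\ln N$, and $\tau_0\defeq k/(N\Lambda)$. Direct the split graph from $L$ to $R$. Add a node $o$ and \emph{slack arcs} $l\to o$ and $o\to r$ for all $l\in L$ and $r\in R$. Put
\[
\Delta_{lr}\defeq y(l)-y(r),\qquad\Delta_{lo}\defeq y(l)-1,\qquad\Delta_{or}\defeq-y(r).
\]
The \emph{class} of an edge $u^+v^-$ is the largest $j\ge0$ with $2^jk\le\theta|u-v|$, or $0$ if there is none. Slack arcs have class $0$. There are $O(\log N)$ classes, and class $j$ has $O(2^jkN/\theta)$ arcs. For an arc $a$ of class $j$, let $\tau_a\defeq2^j\tau_0$. Define
\[
x_a\defeq N^{-4}\exp(\Delta_a/\tau_a),\qquad f(y)\defeq\val(y)+\sum_a\tau_ax_a.
\]
For any arc weights $x$, let $d_x\defeq\chi-\dv x$, where $\chi$ is $1$ on $L$, is $-1$ on $R$, and has sum zero. At the weights just defined, $\nabla f=-d_x$ on $L\cup R$.

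\begin{lemma}\label{lem:sublevel}
We have $f(0)\le2k/\theta$ and $f\ge-k$. If $f(y)\le f(0)$, then $\sum_ax_a\le6N\Lambda/\theta$ and $\Delta_a\le\Lambda\tau_a$ for every $a$.
\end{lemma}
\begin{proof}
First, $f(0)\le|S|+1$. Next, $\val(y)$ is the sum of $-\Delta_a$ over $N$ arcs of class $0$, namely the loops and the slack arcs of sources and sinks. Each of these satisfies $-\Delta_a+\tau_0x_a/2\ge-\tau_0\ln(2N^4)\ge-k/N$. Hence $f(y)\ge-k+\frac12\sum_a\tau_ax_a$. If $f(y)\le f(0)$, then $\sum_ax_a\le6k/(\theta\tau_0)=6N\Lambda/\theta\le N^3$. This gives $\Delta_a\le7\tau_a\ln N$.
\end{proof}

Descent directions come from the next lemma, which is derived from Fact~\ref{f:flow} in Appendix~\ref{app}.

\begin{lemma}\label{lem:undirected}
There is $\gamma=N^{-o(1)}\le1$ with the following property. Suppose we are given $m$ arcs on $O(N)$ nodes, capacities $c\ge0$, a demand $d$ with sum zero and $\|d\|_1\le\poly(N)$, and $k\ge1$. With high probability we can find either a signed flow $g$ with $|g|\le c$ and $\|d-\dv g\|_1\le k$, or a set $Z$ with $d(Z)\ge\gamma(c(\partial Z)+k)$. This takes $(m+N)N^{o(1)}$ work and $N^{o(1)}$ depth.
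\end{lemma}

Let $\sigma\defeq\gamma/20$, $\eta\defeq\sigma\tau_0$, and $w\defeq\sigma^2k/(CN\log N)$. Starting from $y=0$, perform the following rounds $t=0,1,\dots$.
\begin{enumerate}
\item For every $j$ with $2^j\mid t$, refresh each arc $a$ of class $j$. Set $\hat x_a=x_a$ if $x_a\ge2N^{-4}$, and $\hat x_a=0$ otherwise. Round $\hat x_a$ to an adjacent multiple $\tilde x_a$ of $w$, independently and without bias.
\item Apply Lemma~\ref{lem:undirected} to the support of $\tilde x$, with capacities $\tilde x$ and demand $d_{\tilde x}$. Stop if it returns a flow $g$.
\item Otherwise it returns a set $Z$. If $o\notin Z$, add $\eta$ to $y$ on $Z$. If $o\in Z$, subtract $\eta$ from $y$ outside $Z$.
\end{enumerate}

\begin{lemma}\label{lem:progress}
With high probability, every execution of Step 3 decreases $f$ by at least $\eta\sigma k$. Moreover, in Step 2 every arc with $\tilde x_a>0$ has $\Delta_a\ge0$.
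\end{lemma}
\begin{proof}
Between refreshes, $\Delta_a$ changes by at most $2^j\eta=\sigma\tau_a$. So $x_a$ changes by a factor of at most $e^\sigma<2$. This proves the second claim, and gives $\hat x_a\le2x_a$ and $|\hat x_a-x_a|\le2\sigma x_a+4N^{-4}$.

Fix a refresh of one class and a node set $Z$, and let $P$ be the arcs of that class leaving $Z$. The variance of $\tilde x_a$ is at most $w\hat x_a$. By Bernstein's inequality,
\[
|\tilde x(P)-\hat x(P)|\le\sigma\hat x(P)+\frac{\sigma k}{1+\log_2N}
\]
except with probability $e^{-10N}$. Take a union bound over all $Z$ and all refreshes, and sum over the classes. For the set $P$ of all arcs leaving any $Z$, we get
\begin{equation}\label{eq:cuts}
|\tilde x(P)-x(P)|\le4\sigma(x(P)+k).
\end{equation}
Apply this to the returned set $Z$ and its complement:
\[
d_x(Z)\ge\bigl(20\sigma(1-8\sigma)-8\sigma\bigr)(x(\partial Z)+k)\ge4\sigma(x(\partial Z)+k).
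\]
Since $e^u\le1+u+u^2$ for $|u|\le1$, Step 3 changes $f$ by at most $-\eta d_x(Z)+\eta\sigma x(\partial Z)\le-\eta\sigma k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordered} for $k>N^{3/5}$]
By Lemmas~\ref{lem:sublevel} and~\ref{lem:progress}, there are $O(1/(\theta\eta\sigma))=N^{1+o(1)}/(k\theta)$ rounds. This gives the depth. Applying \eqref{eq:cuts} to $L$ and to $\{o\}$ shows that $\tilde x$ has total weight $\tO(N/\theta)$, so its support has size $N^{2+o(1)}/(k\theta)$. Step 2 thus costs $N^{3+o(1)}/(k\theta)^2\le N^{9/5+o(1)}/\theta^2$ in total. Class $j$ has $O(2^jkN/\theta)$ arcs and is refreshed once every $2^j$ rounds, so Step 1 costs $N^{2+o(1)}/\theta^2$ in total.

At termination, let $x'\defeq\tilde x+g\ge0$, so that $\|d_{x'}\|_1\le k$. Let $\bar y$ be $y$ clipped to $[0,1]$. On the support of $x'$ we have $\Delta_a\ge0$. Depending on the type of the arc, this means $\bar y(l)\ge\bar y(r)$, or $\bar y(l)=1$, or $\bar y(r)=0$. Writing $x'(u)$ for the total weight at a node $u$, we obtain
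\[
\sum_{\text{edges }lr}x'_{lr}\ \ge\ \sum_l(1-\bar y(l))\,x'(l)+\sum_r\bar y(r)\,x'(r)\ \ge\ N_0+\val(\bar y)-k.
\]
Scaling down the edges at overfull nodes loses at most $k$. Fact~\ref{f:round} then gives a matching of size at least $N_0+\val(\bar y)-3k$. If its size is at least $N_0+k$, we return paths. Otherwise $\val(\bar y)\le4k$. By Lemma~\ref{lem:sublevel}, every edge satisfies $\bar y(u^+)-\bar y(v^-)\le\max\{k/N,\theta|p(u)-p(v)|\}$. Raising all right labels by $k/N$, capped at $1$, yields a $\theta$-valid labeling of value at most $5k$.
\end{proof}

\subsection{Finding Few Paths by Block Pivoting}\label{sec:few}

Let
\[
b\defeq\lceil N^{4/5}\rceil,\qquad h\defeq\lceil N/b\rceil,\qquad\kappa\defeq\lceil\sqrt b\rceil,\qquad Y\defeq\lceil Ch\log N/\theta\rceil.
\]
Vertex $v$ and its nodes belong to \emph{block} $\lceil v/b\rceil$, and now $p(v)\defeq\lceil v/b\rceil/h$. An edge of the split graph is \emph{internal} if its ends lie in one block, and \emph{external} otherwise. An external edge has \emph{class} $j$ if its block numbers differ by an amount in $[2^j,2^{j+1})$.

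We maintain a matching $M$, integer labels $y$, and a sample of the external edges. The residual digraph has an arc $l\to r$ for every edge and an arc $r\to l$ for every edge of $M$. Unmatched nodes are \emph{free}. The following arcs are \emph{admissible}:
\begin{itemize}
\item internal arcs whose ends have equal labels;
\item arcs $l\to r$ of sampled external edges with $y(l)>y(r)$;
\item arcs $r\to l$ of external edges of $M$ with $y(r)>y(l)$.
\end{itemize}
Start with $y=0$ and with $M$ equal to the set of loops. For $t=0,\dots,Y-1$, do the following.
\begin{enumerate}
\item For every $j$ with $2^j\mid t$, replace the sample of class $j$ by $\lceil CNY\log N\rceil$ independent draws from that class. Edge $lr$ is drawn with probability proportional to its \emph{weight} $\exp((y(l)-y(r))/2^j)$.
\item Augment along admissible paths until none remains. Stop as soon as $|M|\ge N_0+k$.
\item Let $Z$ be the set reachable by admissible arcs from the free left nodes. Add $1$ to $y$ on $Z$.
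\end{enumerate}

\begin{lemma}\label{lem:labels}
At all times, labels are nondecreasing along internal residual arcs. With high probability, if all $Y$ rounds finish, then $y/Y$ is $\theta$-valid and has value at most $2k$.
\end{lemma}
\begin{proof}
No admissible arc leaves $Z$, and augmentation reverses only admissible arcs. Induction therefore gives the first claim. It also gives $y(r)\le y(l)+1$ for every external edge $lr\in M$.

At the end, free left nodes have label $Y$ and free right nodes have label $0$. Internal edges of $M$ have equal labels at their ends. An admissible path has at most $Y$ external arcs, so $M$ has at most $Y(|M|-N_0)$ external edges. Thus
\[
\val(y/Y)=\sum_{lr\in M}\Bigl(1+\frac{y(r)-y(l)}Y\Bigr)-N_0\le2(|M|-N_0)\le2k.
\]

It remains to check \eqref{eq:valid} on external edges. Fix a class $j$ and let $\Phi$ be its total weight. For a labeling $y'\in\{0,\dots,Y\}^{L\cup R}$ and a set $Z'$, consider the edges $lr$ of the class with $l\in Z'$, $r\notin Z'$, and $y'(l)>y'(r)$. There are $\exp(O(N\log N))$ such edge sets. With high probability, each sample meets every one of them that has at least a $1/Y$ fraction of the weight at sampling time.

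The edge set given by the actual $y$ and $Z$ contains no sampled edge. Weights change by a factor of at most $e$ between samples, so its current weight is at most $e^2\Phi/Y$. Any other edge whose weight grows in Step 3 has weight at most $1$. One round therefore increases $\Phi$ by $O(\Phi/Y+N^2)$, and at the end $\Phi=O(YN^2)$. Hence $y(l)-y(r)=O(2^j\log N)\le Y\theta2^j/h$ throughout the class, as required.
\end{proof}

We now implement Steps 2 and 3 without storing the internal edges of $M$. Call a node \emph{covered} if it is matched by an internal edge. We store the external edges of $M$, the set of covered nodes, and a matrix $\bar W$ defined next. For now, \emph{generic} entries are distinct indeterminates over a prime field of size $N^{\Theta(1)}$.

Let $K$ be the $L\times R$ matrix with generic entries on the internal edges and zeros elsewhere. Let $W\defeq[\,I\mid K\,]$, with columns indexed by $L\cup R$. The set $\B$ of \emph{basic} nodes consists of the uncovered left nodes and the covered right nodes. The \emph{tableau} is $\bar W\defeq W_\B^{-1}W$. Its rows are indexed by $\B$, and it is block diagonal.

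\begin{lemma}\label{lem:tableau}
The matrix $W_\B$ is invertible. Let $E$ be a set of basic nodes and $X$ an equally large set of nonbasic nodes. Then $\bar W[E,X]$ is nonsingular if and only if there are $|E|$ node-disjoint paths of internal residual arcs from $E$ to $X$. Reversing these paths changes the basic set to $(\B\setminus E)\cup X$.
\end{lemma}
\begin{proof}
For a set $\B'$ of $|L|$ columns, $\det W_{\B'}=\pm\det K[L\setminus\B',R\cap\B']$. This is nonzero exactly when some internal matching covers precisely $(L\setminus\B')\cup(R\cap\B')$. In particular $\det W_\B\ne0$.

Take $\B'=(\B\setminus E)\cup X$, so that $\det\bar W[E,X]=\pm\det W_{\B'}/\det W_\B$. Suppose a matching for $\B'$ exists. Its symmetric difference with the internal part of $M$ consists of cycles and of paths whose endpoints are exactly $E\cup X$. In the residual orientation, these paths start in $E$ and end in $X$. Conversely, reversing such paths produces a matching for $\B'$.
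\end{proof}

For a $\phi\times g$ matrix $P$ and a $g\times\phi$ matrix $Q$, a \emph{common basis} is a set of $\phi$ indices that selects independent columns of $P$ and independent rows of $Q$. By the Cauchy--Binet formula, one exists whenever $PQ$ is nonsingular. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:basis}
Let $g\le\poly(N)$. If a common basis exists, one can be found with high probability in $(g\phi^{5/4}+\phi^{13/4})N^{o(1)}$ field operations and $\tO(1)$ depth.
\end{lemma}

\begin{lemma}\label{lem:batch}
Let $\phi^*$ be the maximum number of node-disjoint admissible augmenting paths. With high probability, we can update the stored data to reflect an augmentation along $\min\{\kappa,\phi^*\}$ such paths. We can also compute $Z$. Each task takes $N^{9/5+o(1)}\poly(1/\theta)$ work and $\tO(Y)$ depth.
\end{lemma}
\begin{proof}
Define a matrix $\Gamma$ on the nodes as follows. If $u$ is basic, $v$ is nonbasic, and $y(u)=y(v)$, put $\Gamma_{uv}=\bar W_{uv}$. If $u\to v$ is an admissible external arc, let $\Gamma_{uv}$ be generic. All other entries are zero. Sort the nodes into at most $2Y+2$ \emph{layers} by decreasing label, with basic nodes before nonbasic nodes of the same label. Every nonzero entry of $\Gamma$ points to a later layer.

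Consider a maximal run of internal arcs on an admissible path that starts at a free left node. The first node of the run is an uncovered left node or a covered right node, so it is basic. If the path ends at a left node or at a free right node, then the last node of the run is a covered left node or an uncovered right node, so it is nonbasic. Conversely, an internal path between equal labels is admissible by Lemma~\ref{lem:labels}. By Lemma~\ref{lem:tableau}, the left nodes of $Z$ are therefore those reachable from free left nodes along nonzero entries of $\Gamma$. The right nodes of $Z$ are their admissible out-neighbors. One sweep finds $Z$ in $\tO(Nb+NY)$ work.

\emph{Backward sweep.} Give each free right node $v$ a generic row vector $\beta(v)$ of length $\kappa$. The row of $\Gamma$ at such a node is zero. For every other node $u$, in reverse layer order, compute
\begin{equation}\label{eq:beta}
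\beta(u)\defeq\rho_u\sum_v\Gamma_{uv}\beta(v),
\end{equation}
where $\rho_u$ is generic. Let $\phi$ be the rank of the vectors at the free left nodes. We claim that $\phi\ge\min\{\kappa,\phi^*\}$.

Take that many disjoint admissible augmenting paths, with starts $S'$ and ends $T'$. Since the vectors at $T'$ are generic, it suffices to show that the $[S',T']$ minor of $(I-\operatorname{diag}(\rho)\Gamma)^{-1}$ is nonzero. The matrix $I-\operatorname{diag}(\rho)\Gamma$ is unit triangular. By Jacobi's identity, that minor equals, up to sign, the determinant of this matrix with rows $T'$ and columns $S'$ deleted.

Let $U$ be the set of nodes on the paths, omitting the interior nodes of internal runs. The coefficient of $\prod_{u\in U\setminus T'}\rho_u$ in the determinant is $\pm\det\Gamma[U\setminus T',U\setminus S']$. In it, take the coefficient of the product of the variables of the external arcs on the paths. The result is $\pm\prod_j\det\bar W[E_j,X_j]$, where $E_j$ and $X_j$ are the starts and ends of the runs with label $j$. This is nonzero by Lemma~\ref{lem:tableau}, which proves the claim.

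To compute $\phi$, multiply the matrix of vectors at the free left nodes on the left by a generic matrix with $\kappa$ rows, and find the largest nonzero leading principal minor. From now on keep only the first $\phi$ coordinates of $\beta$.

\emph{Forward sweep.} We move a \emph{front} of $\phi$ nodes through the layers, keeping their vectors independent. The initial front consists of free left nodes. It is found by Lemma~\ref{lem:basis} with a generic $P$.

When a layer is processed, the front nodes in that layer \emph{advance}, unless they are free right nodes. All other front nodes stay. We form matrices $P$ and $Q$, with the rows of $P$ indexed by the front. Each index has a column of $P$ and a \emph{head} $v$, and its row of $Q$ is $\beta(v)$. There are three kinds of indices:
\begin{itemize}
\item a staying node $u$, with column $e_u$ and head $u$;
\item an admissible external arc $u\to v$ from an advancing node, with column $\rho_u\Gamma_{uv}e_u$ and head $v$;
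\item if the layer is basic, a nonbasic node $v$ of the same label, with column $\sum_{u\text{ advancing}}\rho_u\Gamma_{uv}e_u$ and head $v$.
\end{itemize}
By \eqref{eq:beta}, $PQ$ is the matrix of vectors at the front, so it is nonsingular. Find a common basis and let its heads form the new front. They have independent vectors, so in particular they are distinct.

The chosen columns of $P$ are independent. Hence every staying node is chosen, and the chosen arcs have distinct tails. Also, the remaining advancing nodes $E_j$ and the chosen indices $X_j$ of the third kind form a nonsingular matrix $\bar W[E_j,X_j]$, where $j$ is the current label. By Lemma~\ref{lem:tableau}, there are disjoint internal paths from $E_j$ to $X_j$, and they stay at label $j$.

The interior nodes of these paths are covered. A covered node has no external arc entering it if it is a left node, and none leaving it if it is a right node. So every covered node of label $j$ that ever joins the front lies in $E_j\cup X_j$, and the interiors avoid all fronts. The final front consists of free right nodes. The chosen arcs and the internal paths therefore form $\phi$ node-disjoint admissible augmenting paths. In particular $\phi=\min\{\kappa,\phi^*\}$.

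\emph{Update.} The chosen arcs determine the new external edges of $M$. The new basic set is obtained by exchanging every $E_j$ for $X_j$. Any subset of these exchanges is also valid, because the paths are disjoint. Within each block, group the exchanges of consecutive labels into chunks of at most $2\kappa$ nodes, all but the last having at least $\kappa$. There are at most $Y+1$ chunks in a block and at most $h+Y+1$ in total. A chunk multiplies the block's tableau by the inverse of a matrix that differs from the identity in at most $2\kappa$ columns. By Fact~\ref{f:mm}, this costs $b^{2+o(1)}$. Blocks are processed in parallel.

\emph{Cost.} In the backward sweep, a set of $c\le2b$ nodes sharing a block and a label costs $\lceil\kappa/\sqrt c\,\rceil c^{2+o(1)}\le cb^{1+o(1)}$. These costs sum to $Nb^{1+o(1)}$. The external arcs cost $\tO(NY\kappa)$. The forward sweep has $\tO(NY)$ indices over all layers, so it costs $(NY\kappa^{5/4}+Y\kappa^{13/4})N^{o(1)}$. This also covers the computation of $\phi$. The update costs $Yb^{2+o(1)}$. Each term is within the claimed work, and each layer or chunk has depth $\tO(1)$.

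\emph{Randomization.} In the actual algorithm, every indeterminate is replaced by an independent random field element. Fix all other random choices and consider the entire symbolic execution. It makes $\poly(N)$ zero tests and divisions, on rational functions of degree $\poly(N)$. Indeed, a tableau entry is a ratio of minors of $W$, regardless of earlier updates. An entry of $\beta$ is a polynomial of degree $O(Y)$ in tableau entries and fresh variables. Lemma~\ref{lem:basis} increases degrees only by a polynomial factor, as its proof shows. By the Schwartz--Zippel lemma, with high probability the substitution changes no test and makes no divisor vanish. The two executions then agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordered} for $k\le N^{3/5}$]
The initial tableau costs $hb^{9/4+o(1)}=N^{2+o(1)}$. In Step 2 we apply Lemma~\ref{lem:batch} until it finds fewer than $\kappa$ paths.

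We claim that no admissible augmenting path then remains. Give the admissible arcs before the last call capacity $\infty$ from left to right and capacity $1$ from right to left, and give free nodes unit supply or demand. Integral flows correspond to node-disjoint paths, so the last call found a maximum flow. Every arc that is admissible afterwards is a residual arc of this flow. The claim follows.

There are at most $Y+k/\kappa+1=\tO(N^{1/5}/\theta)$ calls, so Steps 2 and 3 meet the stated bounds. Class $j$ has $O(2^jNb)$ edges and is sampled at most $1+Y/2^j$ times. Step 1 thus costs $\tO(N^2+NbY+NY^2)$ in total.

If all rounds finish, we return the labeling of Lemma~\ref{lem:labels}. Otherwise $|M|\ge N_0+k$. In that case we use Fact~\ref{f:ipm} to find a perfect matching on the covered nodes of every block, in $\tO(hb^2)$ work and $\tO(\sqrt b)$ depth. Together with the stored external edges, this is an explicit matching of size $|M|$, and it gives the paths.
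\end{proof}

\subsection{Computing the Order}\label{sec:order}

Let $G$ be a digraph on a set $V$ of $n$ vertices, with $n$ large. We fix the following parameters, each of which is poly-logarithmic or inverse poly-logarithmic in $n$:
\begin{gather*}
H\defeq\lceil\log_2n\rceil+1,\qquad\lambda\defeq\lceil C\log^2n\rceil,\qquad\eps\defeq\frac1{160\lambda},\qquad\mu\defeq\frac{500\lambda H}\eps,\\
\zeta\defeq\frac1{4(\lceil2\ln n/\eps\rceil+1)},\qquad\nu\defeq\frac{1000\lambda H^2}\zeta,\qquad\theta\defeq\frac1{200\nu H}.
\end{gather*}
The \emph{load} of a nonnegative weighting of arcs is the largest total weight entering, or leaving, a single vertex.

A \emph{hierarchy} consists of an order on $V$, an \emph{exceptional set} $F\subseteq V$, and at most $H$ \emph{levels}. Each level is a collection of \emph{clusters} $(I,Q)$, where the sets $I$ are disjoint intervals of the order and $Q\subseteq I$. The pairs in $Q\times Q$ are the \emph{links} of that level. We require two properties.
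\begin{itemize}
\item[(H1)] Every edge that goes backward in the order has an end in $F$, or has both ends in $I$ and at least one end in $Q$ for some cluster $(I,Q)$.
\item[(H2)] A weighting of load at most $1$ on the links of one level can be replaced by a weighting, with the same divergence, of edges of $G$ and links of lower levels. The new weighting has load at most $\nu/H$ on the edges and at most $1/H$ on each lower level. The replacement takes $\tO(n^2)$ work and $\tO(1)$ depth.
\end{itemize}
Any order, with $F=V$ and no levels, is a hierarchy.

Suppose that \emph{source tokens} and \emph{sink tokens} are placed on the vertices of a set $U\subseteq V$, with at most $\mu$ of each kind per vertex. We build a network $D_U$ on $\tO(|U|)$ vertices.
\begin{itemize}
\item Each $v\in U$ has $\nu$ \emph{copies}. For each edge $(u,v)$ of $G[U]$, all copies of $u$ point to all copies of $v$.
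\item For each cluster $(I,Q)$, every $v\in Q\cap U$ has an \emph{entrance} and an \emph{exit}. The copies of $v$ point to its entrance, and its exit points to the copies of $v$. All entrances of the cluster point to all its exits.
\item A source token at $v$ is a source pointing to the copies of $v$. A sink token at $v$ is a sink to which the copies of $v$ point.
\end{itemize}
The vertices belonging to one $v$ are consecutive in $D_U$, and these groups follow the order of $V$. A path in $D_U$ projects to a walk along edges and links.

\begin{lemma}\label{lem:cut}
Let $q\ge\max\{1,|F\cap U|\}$ be an integer, suppose there are at most $\mu q$ source tokens, and let $k\defeq\eps\mu q/100=5\lambda Hq$. With high probability, in $\tO(|U|^{2+o(1)})$ work and $n^{2/5+o(1)}$ depth, we can find one of the following:
\begin{enumerate}
\item $k$ vertex-disjoint paths in $D_U$ from source tokens to sink tokens;
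\item a partition $U=\Lo\cup X\cup\Hi$ with no edge from $\Hi$ to $\Lo$ and $|X|\le\zeta q$, such that $\Lo$ carries at most $\eps\mu q/2$ source tokens and $\Hi$ carries at most $\eps\mu q/2$ sink tokens.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\theta\le\eps/100$, Theorem~\ref{thm:ordered} applies. Suppose it returns a labeling. For a vertex $a$ of $D_U$, put $z^\pm(a)\defeq y(a^\pm)+\theta p(a)$. Then $z^-(a)-z^+(a)=\ell(a)$, and \eqref{eq:valid} becomes
\begin{equation}\label{eq:tilt}
z^+(a)-z^-(a')\le2\theta\max\{p(a)-p(a'),0\}\quad\text{for every edge }(a,a').
\end{equation}
Identify each $v\in U$ with a copy of smallest $\ell$, so that $\sum_{v\in U}\ell(v)\le5k/\nu$. Let $J_v\defeq[z^+(v),z^-(v)]$. For a cluster $(I,Q)$, let $w_I$ be $2\theta$ times the difference between the largest and smallest values of $p$ on the vertices belonging to $I\cap U$. On each level, $\sum_Iw_I\le2\theta$.

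For a threshold $t\in[1/3,2/3]$, put $v$ in $X$ if any of the following holds:
\begin{itemize}
\item $t\in J_v$;
\item $v\in F$ and $\operatorname{dist}(t,J_v)\le2\theta$;
\item $v\in Q$ and $\operatorname{dist}(t,J_v)\le w_I$ for some cluster $(I,Q)$.
\end{itemize}
Put every other vertex in $\Hi$ or $\Lo$ according to whether $J_v$ lies above or below $t$. We choose $t$ to minimize $|X|$, by sorting.

Suppose an edge $(u,v)$ has $z^+(u)>t>z^-(v)$. By \eqref{eq:tilt}, it goes backward, and both $J_u$ and $J_v$ are within $2\theta(p(u)-p(v))$ of $t$. By (H1), one of its ends is in $X$. So no edge goes from $\Hi$ to $\Lo$.

At most $50k=\eps\mu q/2$ tokens have $\ell>1/10$. Any other source token at $v$ gives $z^-(v)\ge0.9-2\theta>t$, so $v\notin\Lo$. Any other sink token at $v$ gives $z^+(v)\le0.1+3\theta<t$, so $v\notin\Hi$.

To bound the minimum of $|X|$, take $t$ uniformly at random. Fix a cluster $(I,Q)$. For $v\in Q\cap U$, let $\ell'(v)$ be the sum of $\ell$ over $v$, its entrance, and its exit. Call $v$ \emph{tight} if $\ell'(v)\le\nu w_I$. For tight $u$ and $v$, apply \eqref{eq:tilt} to the three edges from $u$ through its entrance and the exit of $v$ to $v$. This gives $z^-(u)-z^+(v)\le(2\nu+3)w_I$. So the intervals of all tight vertices lie in one interval of that length. Over all clusters, the probability that $t$ is within $w_I$ of a tight interval is at most
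\[
3(2\nu+5)\cdot2\theta H<1/4.
\]
A vertex that is not tight satisfies $0<\operatorname{dist}(t,J_v)\le w_I$ with probability at most $6w_I\le6\ell'(v)/\nu$. The expected number of vertices put in $X$ for any reason other than tightness is thus at most
\[
15k/\nu+12\theta q+30Hk/\nu<\zeta q/2.
\]
By Markov's inequality and a union bound, some $t$ has $|X|\le\zeta q$.
\end{proof}

We use the cut player of~\cite{KRV09,Lou10} in the following form. A proof is included in Appendix~\ref{app}.

\begin{lemma}\label{lem:mix}
Let $s\le n^2$ be even. In each round $i=1,\dots,\lambda$, one player splits $[s]$ into halves, and an adversary then picks a permutation matrix $\Pi_i$ that exchanges them. There is a randomized strategy, using $\tO(s^2)$ work and $\tO(1)$ depth, under which with high probability all entries of $\prod_{i=1}^\lambda(I+\Pi_i)/2$ lie in $[\frac1{2s},\frac3{2s}]$.
\end{lemma}

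\begin{lemma}\label{lem:next}
From a hierarchy with fewer than $H$ levels and exceptional set $F$, we can compute with high probability a hierarchy with one more level and an exceptional set $F'$ with $|F'|\le|F|/2$. This takes $n^{2+o(1)}$ work and $n^{2/5+o(1)}$ depth.
\end{lemma}
\begin{proof}
We compute an ordered partition of $V$ recursively, starting from $U=V$. Let $q\defeq|F\cap U|$. If $q=0$, then $U$ becomes a part. Otherwise, place $\mu$ tokens on each vertex of $F\cap U$ and play the game of Lemma~\ref{lem:mix} on these $s=\mu q$ tokens.

In each round, we match the first half to the second half, and separately the second half to the first. For one direction, apply Lemma~\ref{lem:cut} to the unmatched tokens as long as more than $\eps s$ source tokens are unmatched. Each returned path matches its two ends, and we store it. The remaining tokens are then matched arbitrarily by \emph{fake} pairs. The whole game makes at most $100\lambda/\eps=\mu/(5H)$ calls. If it finishes, $U$ becomes a part.

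If a call returns $(\Lo,X,\Hi)$, we abandon the game and recurse on $\Lo$ and $\Hi$ in parallel. We list the parts of $\Lo$, then the part $X$, and then the parts of $\Hi$. More than $\eps s/2$ source tokens lie outside $\Lo$, and more than $\eps s/2$ sink tokens lie outside $\Hi$. Each of the two sets therefore has at most $(1-\eps/2)q$ vertices of $F$. So games are played at no more than $1/(4\zeta)$ recursion depths, on disjoint sets at each depth. This gives the work and depth bounds. It also shows that the sets $X$ have total size at most $|F|/4$.

Consider a finished game. Let $P\defeq\prod_i(I+\Pi_i)/2$. Let $B_i$ be $(I+\Pi_i)/2$ with the fake pairs deleted, and let $P'\defeq B_1\cdots B_\lambda\le P$. There are at most $2\lambda\eps s$ fake pairs, and each removes total mass at most $1/2$. So the entries of $P-P'$ sum to at most $s/160$. For $v\in F\cap U$, let $\alpha_v$ be the average of the rows of $P'$ indexed by its tokens, and let $\beta_v$ be the average of the corresponding columns. Call $v$ \emph{good} if both vectors have sum at least $19/20$. At most $q/4$ vertices are not good.

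Let $F'$ consist of the sets $X$ and the vertices that are not good. Then $|F'|\le|F|/2$. Order $V$ by part, and by the old order within each part. Replace every old cluster by its intersections with the parts. Add a top level with one cluster $(U,(F\setminus F')\cap U)$ for each part $U$.

We check (H1). A backward edge between different parts has an end in some set $X$. A backward edge within a part was backward in the old order. So either an old cluster accounted for it, and its restriction still does, or it has an end in $F$. In the second case, that end lies in $F'$ or in the set $Q$ of the new cluster.

The old levels have only lost links, but their replacements may use links that have been lost. We therefore keep every link ever created available for use in (H2), at its original level. Each stored replacement handles all links of its level as first created, and $D_U$ uses a subset of them. It remains to prove (H2) for the new level.

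For good $u$ and $v$, Lemma~\ref{lem:mix} gives
\[
c_{uv}\defeq\langle\alpha_u,\beta_v\rangle\ge\frac1{2s}-2\cdot\frac1{20}\cdot\frac3{2s}\ge\frac1{3s}.
\]
Put $B_{\lambda+i}\defeq B_i$. Consider all walks from a token of $u$ to a token of $v$ along nonzero entries of $B_1,\dots,B_{2\lambda}$. Give each one the weight $2^{-2\lambda}/(\mu^2c_{uv})$. These weights sum to $1$. Replacing each matched pair on a walk by its stored path gives a unit flow from $u$ to $v$. We use this flow in place of the link $(u,v)$.

Let $1_u$ indicate the tokens of $u$. The entries of $\beta_v$ are at most $3/(2s)$, and all $B_i$ are doubly substochastic. So the weight that this flow puts on a pair $(a,a')$ at step $i\le\lambda$ is at most
\[
3s\cdot\frac{(1_u^\top B_1\cdots B_{i-1})_a}\mu\cdot\frac12\cdot\frac3{2s}.
\]
Summing over a weighting of links with load at most $1$ gives at most $9/(4\mu)$. The steps $i>\lambda$ are symmetric. Each stored path thus receives weight at most $5/\mu$. The paths from one call are disjoint in $D_U$, and there are at most $\mu/(5H)$ calls. So each vertex of $D_U$ carries weight at most $1/H$. Since the parts are disjoint, this gives the loads in (H2).

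To compute the weights, let $\Omega_{aa'}$ be the weight of the link $(u,v)$ divided by $\mu^2c_{uv}$, for tokens $a$ of $u$ and $a'$ of $v$. The weights at step $i$ form the entrywise product of $B_i$ with $(B_1\cdots B_{i-1})^\top\Omega\,(B_{i+1}\cdots B_{2\lambda})^\top$. Each $B_i$ has $O(s)$ nonzero entries, so this takes $\tO(s^2)$ work and $\tO(1)$ depth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that the graph has a perfect matching. Given a matching, direct its edges from right to left and all other edges from left to right. This gives a network $G$ whose sources and sinks are the $q$ free left vertices and the $q$ free right vertices. It has $q$ vertex-disjoint paths from sources to sinks.

At most $H$ applications of Lemma~\ref{lem:next} give a hierarchy for $G$ with $F=\emptyset$. Apply Lemma~\ref{lem:cut} to $U=V$, with $\mu$ tokens on every source and every sink. In the second outcome, every source-to-sink path would meet $X$, a source in $\Lo$, or a sink in $\Hi$. There are at most $(\zeta+\eps)q<q$ such vertices, which is impossible. So we obtain at least $q$ disjoint paths in $D_V$.

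These paths have load at most $\nu$ on the edges and at most $1$ on each level. Apply (H2) to the levels from the top down. The load of each level stays below $(1+1/H)^H<3$. We end with a flow in $G$ of value at least $q$ and load at most $4\nu$. Dividing it by $4\nu$ and filling the loops gives a fractional matching of size at least $N_0+q/(4\nu)$ in the split graph of $G$. By Fact~\ref{f:round}, we get at least $q/(8\nu)$ disjoint augmenting paths. Hence $O(\nu\log n)$ repetitions produce a perfect matching.

For a general bipartite graph with sides of sizes $n_1$ and $n_2$, binary search for the maximum matching size $z$. Add $n_2-z$ vertices to the first side and $n_1-z$ vertices to the second, each adjacent to all original vertices on the opposite side. The new graph has a perfect matching if and only if the original has a matching of size $z$. Run the algorithm above for its allotted work and depth, and reject $z$ if it does not return a perfect matching.
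\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For disjoint paths, attach a new source or sink to each terminal and find a maximum matching of the split graph. A nonnegative matrix can be scaled to arbitrary accuracy if and only if its support has a perfect matching. It can be scaled exactly if and only if, in addition, every edge of the support lies in a perfect matching~\cite{SK67,LSW00}. Given one perfect matching, this holds exactly when each connected component of its residual digraph is strongly connected. Two reachability computations test this within our bounds~\cite{ABPS26}.
\end{proof}

\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:undirected}]
Let $\delta\defeq2^{-\sqrt{\log N}}$ and $I\defeq\lceil C\sqrt{\log N}\rceil$. Stage $i=1,\dots,I$ uses the undirected capacities $c_i\defeq4^{i-I-1}c$. Let $d_i$ be the demand left by the earlier stages, and let $D_i\defeq\|d_i\|_1/2$. As soon as the remaining demand has norm at most $k$, return the sum of the flows found. This is feasible because $\sum_ic_i\le c$.

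Otherwise, join a new source to the nodes with $d_i>0$ and a new sink to the nodes with $d_i<0$, using capacities $|d_i|$. Apply Fact~\ref{f:flow}. If the flow has value at least $(1-3\delta)D_i$, keep it. Then $D_{i+1}\le3\delta D_i$, so $I$ such stages suffice.

If the flow is smaller, the cut has capacity at most $\frac{(1+\delta)(1-3\delta)}{1-\delta}D_i\le(1-\delta)D_i$. This capacity equals $D_i-d_i(Z)+c_i(\partial Z)$, where $Z$ is the source side. The earlier stages sent at most $c_i(\partial Z)/3$ out of $Z$. Hence $d(Z)\ge\frac23c_i(\partial Z)+\delta k/2$, and we may take $\gamma\defeq\min\{4^{-I},\delta\}/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
We maintain a set $A$ of accepted indices and a set $E$ of undecided indices, such that $A$ extends to a common basis inside $A\cup E$. We stop when $|A|=\phi$.

At the start of an iteration, complete the columns $P_A$ to a square matrix with generic columns. Multiply the original $P$ by the inverse of this matrix and drop the first $|A|$ rows. Treat $Q$ in the same way, transposed. The common bases of the resulting $P'$ and $Q'$ inside $E$ are exactly the extensions of $A$. Since we always start from the original matrices, the degrees of all expressions are only polynomially larger than those of the input.

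For $Z\subseteq E$, let $r(Z)$ be the largest number of elements of $Z$ in a common basis, and call the bases attaining it \emph{optimal}. Let $i\defeq\lfloor|E|/2\rfloor$. Choose $Z$ uniformly among the sets of size $i$ or among the sets of size $i+1$, each size with probability $1/2$. Discard the indices that lie in no optimal basis, and accept those that lie in all of them. This preserves the invariant.

An index $e\notin Z$ is discarded if and only if $r(Z+e)=r(Z)$. An index $e\in Z$ is accepted if and only if $r(Z-e)<r(Z)$. Let $\pi$ be the probability that adding a random new element to a random set of size $i$ increases $r$. The expected number of decided indices is at least
\[
\tfrac12\bigl((|E|-i)(1-\pi)+(i+1)\pi\bigr)\ge|E|/4.
\]
So $O(\log N)$ iterations suffice with high probability.

To perform an iteration, take generic $\rho_e$ and form $M(z)\defeq\sum_{e\in E}\rho_ez^{[e\in Z]}P'_eQ'_e$, where $P'_e$ is a column and $Q'_e$ is a row. By the Cauchy--Binet formula, $\det M(z)$ has one distinct monomial in $\rho$ for each common basis. Its degree in $z$ is therefore $r(Z)$. The terms that contain $\rho_e$ sum to
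\[
\rho_ez^{[e\in Z]}\,Q'_e\operatorname{adj}(M(z))\,P'_e.
\]
The coefficient of $z^{r(Z)}$ in this sum is zero exactly when $e$ lies in no optimal basis. It equals the leading coefficient of $\det M(z)$ exactly when $e$ lies in all of them.

We interpolate $\det M(z)$ and $\operatorname{adj}M(z)$ from $\phi+1$ generic points, in $\phi^{13/4+o(1)}$ operations. Only two coefficient matrices of the adjugate are needed. Forming $M(z)$ and testing all indices then take $O(g/\phi)$ products of matrices of order at most $\phi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Let $c_a$ be column $a$ of the current product, minus $\vec1/s$. Then $\sum_ac_a=0$. Let $\psi\defeq\sum_a\|c_a\|_2^2$, which is initially less than $s$. Draw a standard Gaussian vector $g$, put $u_a\defeq\langle g,c_a\rangle$, and split $[s]$ at a median $m$ of these numbers.

Let $a'$ be the preimage of $a$ under the adversary's permutation. The new column is $(c_a+c_{a'})/2$, so $\psi$ decreases by $\frac14\sum_a\|c_a-c_{a'}\|_2^2$. With high probability, $(u_a-u_{a''})^2\le O(\log n)\|c_a-c_{a''}\|_2^2$ for all pairs $a,a''$. Since $a$ and $a'$ lie in opposite halves,
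\[
\sum_a(u_a-u_{a'})^2\ge2\sum_a(u_a-m)^2\ge2\sum_au_a^2.
\]
The quadratic form $\sum_au_a^2$ has mean $\psi$ and second moment at most $3\psi^2$. By the Paley--Zygmund inequality, it is at least $\psi/2$ with probability at least $1/12$. So $\psi$ never increases, and in each round it shrinks by a factor $1-\Omega(1/\log n)$ with constant probability. After $\lambda$ rounds, $\psi\le1/(4s^2)$ with high probability, which proves the lemma.
\end{proof}

\end{document}
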